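\documentclass[12pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[lined,boxed]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\IL}{\mathbf{IL}}
\newcommand{\All}{\mathbf{IL}(\mathrm{All})}
\newcommand{\Sot}{\mathsf{S}^1_2}
\newcommand{\ISig}{\mathsf{I}\Sigma_1}
\newcommand{\Con}{\mathrm{Con}}

\title{Robust Principles of Interpretability: The Logic of All Reasonable Theories via L\"ob's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the modal principles of relative interpretability that are provable in every reasonable arithmetical theory, and we determine them by applying L\"ob's Theorem in a weak common subtheory. This answers a question of Visser. The resulting logic $\All$ is the logic of a simple class of finite frames, and it is generated by a calculus with one modal rule. It is PSPACE-complete, and it is not finitely axiomatizable.
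\end{abstract}

\section{Introduction}

Which laws of relative interpretability hold regardless of the theory we start from? For provability, the corresponding question has a stable answer: by Solovay's theorem \cite{Solovay}, Peano Arithmetic and its sound axiomatizable extensions all have the provability logic $\mathbf{GL}$. Interpretability is more delicate. Given a theory $T$, read $A\rhd B$ as ``$T+A$ interprets $T+B$'', and let $\IL(T)$ be the set of modal formulas all of whose instances $T$ proves. This set always contains a basic system $\IL$. Berarducci \cite{Berarducci} and Shavrukov \cite{Shavrukov} showed that for Peano Arithmetic it is $\mathbf{ILM}$, which adds the scheme
\[
(A\rhd B)\to\big((A\wedge\Box C)\rhd(B\wedge\Box C)\big).
\]
Visser \cite{Visser90} showed that for finitely axiomatized theories such as $\ISig$ it is $\mathbf{ILP}$, which instead adds $(A\rhd B)\to\Box(A\rhd B)$. Neither logic contains the other.

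Visser therefore asked for the common core $\All$, the intersection of $\IL(T)$ over all ``reasonable'' theories, meaning those with enough arithmetic to code their own syntax. The question is the subject of Joosten and Visser \cite{JV00}, and it appears in the problem list of Beklemishev and Visser \cite{BV}. The first candidate answer was $\IL$ with a principle called $\mathsf W$ \cite{Visser90}. Visser then found a missing principle $\mathsf{M}_0$ \cite{Visser91}, and the revised candidate was found to miss a principle $\mathsf P_0$ \cite{JV00}. Goris and Joosten added a principle $\mathsf R$ \cite{GJ11}, and later two infinite series \cite{GJ20}.

Each of these advances raised the lower bound. From above, $\All$ was known to be properly contained in $\mathbf{ILM}\cap\mathbf{ILP}$ \cite{Visser98}. To our knowledge no matching bounds were available, and it was not known whether $\All$ is recursively enumerable.

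Our approach resembles the treatment of the Prisoner's Dilemma by Barasz, Christiano, Fallenstein, Herreshoff, LaVictoire and Yudkowsky \cite{BCFHLY}. Their agents act when they find a proof. A circle of such agents, each waiting for a proof about the next, is resolved by the following theorem \cite{Lob}, which we state for the weak arithmetic $\Sot$ of Buss \cite{Buss}.

\begin{theorem}[L\"ob's Theorem]\label{lob}
Let $U$ be a theory with a polynomial-time set of axioms and a fixed interpretation of $\Sot$, and let $\Box_U$ be its provability predicate. If $U\vdash\Box_U\varphi\to\varphi$, then $U\vdash\varphi$.
\end{theorem}

The agents of \cite{BCFHLY} may use different and even incompatible formal systems, because L\"ob's Theorem need only be applied in a weak system that they share. Our treatment of a circle of interpretations is analogous. From each interpretation we keep a finite piece, which a weak subtheory of $T$ can check, and we apply L\"ob's Theorem in that subtheory. This gives a rule of inference that is sound for every reasonable theory (Theorem \ref{sound}). To show that nothing else is sound, we use theories which behave like those agents, acquiring an axiom when a certain proof is found.

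The answer is short to state. Take a finite set with a preorder $S$ and a relation $R$ such that
\begin{enumerate}[(F1)]
\item if $xRy$, then $xSy$ and not $ySx$;
\item if $xRy$, $ySz$ and $zRu$, then $xRu$.
\end{enumerate}
Let $A\rhd B$ hold at $x$ when every $R$-successor of $x$ satisfying $A$ is $S$-related to an $R$-successor of $x$ satisfying $B$. Then \emph{$\All$ is exactly the logic of these frames} (Theorem \ref{main}). It is decidable, and in fact PSPACE-complete (Corollary \ref{pspace}). No finite list of schemes axiomatizes it (Theorem \ref{nonfinite}).

Several ingredients come from earlier work. Approximating a theory so that it behaves as if finitely axiomatized is a method of Joosten and Visser \cite{JV04}, developed further with Mikec \cite{JMV}. Our use of L\"ob's Theorem extends the second incompleteness theorem for interpretations, due to Feferman \cite{Feferman} and Pudl\'ak \cite{Pudlak}. The ordered premises of our rule resemble those of Sasaki's calculus for $\IL$ \cite{Sasaki}. Frames with a single relation $S$ are due to Visser (see \cite{Berarducci,Visser98}), and our upper bound uses his completeness theorem for $\mathbf{ILP}$.

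The paper is organized as follows. Section \ref{formal} fixes the framework. Section \ref{circles} introduces the rule and proves it sound. Section \ref{frames} builds a finite countermodel to each formula that the rule fails to derive, and Section \ref{theories} turns each countermodel into a theory. Section \ref{obstacles} rules out a finite axiomatization. Section \ref{digression} discusses the word ``reasonable'', and Section \ref{open} lists some open problems.

\section{Interpretations in Formal Logic}\label{formal}

\begin{definition}
A \emph{reasonable theory} is a first-order theory $T$ in a finite signature, together with a $\Delta^b_1$ (polynomial-time) definition of its axioms and a fixed interpretation of $\Sot$ in $T$.
\end{definition}

Arithmetical statements are read in $T$ through the fixed interpretation, and numerals are binary. Some authors also require $T$ to be sequential, or to contain more arithmetic. We will see that the usual requirements of this kind do not change the answer.

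A \emph{translation} $k$ consists of a domain formula and a formula for each symbol of the signature, without parameters. It sends each sentence $\varphi$ to a sentence $\varphi^k$, and it commutes with the propositional connectives. We write $U\succeq V$ for the arithmetical statement that $U$ interprets $V$: there is a $k$ such that $U\vdash\varphi^k$ for every theorem $\varphi$ of $V$. We identify a sentence with the theory that has it as its only axiom.

\emph{Modal formulas} are built from variables and $\bot$ using $\to$ and $\rhd$. We abbreviate $\neg A\rhd\bot$ by $\Box A$, and $\neg\Box\neg A$ by $\Diamond A$. A \emph{$\rhd$-formula} is one of the form $D\rhd E$.

\begin{definition}
A \emph{realization} in $T$ is a map $*$ from modal formulas to sentences of $T$ which commutes with $\bot$ and $\to$, and which sends $A\rhd B$ to the sentence $T+A^*\succeq T+B^*$. The logic $\IL(T)$ consists of the $A$ such that $T\vdash A^*$ for every realization. The logic $\All$ is the intersection of $\IL(T)$ over all reasonable $T$.
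\end{definition}

The weak subtheory we need is a single sentence $\beta$ of the language of $T$. It is the conjunction of the (interpreted) axioms in a finite axiomatization of $\Sot$, the equality axioms, the sentence $\exists x\,(x=x)$, and the statements that the function symbols denote functions. Thus $T\vdash\beta$, and Theorem \ref{lob} applies to $\beta$.

\begin{theorem}[Standard facts]\label{facts}
Let $T$ be reasonable. Then $\Sot$ proves the following, for all sentences $\varphi,\psi$, all translations $k$, and all theories $U,V$ that are single sentences or extensions of $T$ by a sentence.
\begin{enumerate}[(a)]
\item The relation $\succeq$ is transitive. If every theorem of $V$ is a theorem of $U$, then $U\succeq V$. If $U\succeq V$ and $V$ is inconsistent, then so is $U$.
\item If $U+\varphi\succeq V$ and $U+\psi\succeq V$, then $U+(\varphi\vee\psi)\succeq V$.
\item If $\beta$ is a conjunct of $\varphi$, then $\varphi^k\succeq\varphi$.
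\item $\beta+\Con(T+\varphi)\succeq T+\varphi$.
\end{enumerate}
Moreover:
\begin{enumerate}[(a)]
\setcounter{enumi}{4}
\item For each $\exists\Sigma^b_1$ formula $\sigma(x)$, the theory $\Sot$ proves $\forall x\,(\sigma(x)\to\Box_\beta\,\sigma(\dot x))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (a)--(c) are the usual polynomial-time manipulations of translations and proofs, and (d) is the formalized Henkin construction, with $\varphi$ as a parameter. See \cite{Visser91,Visser17}. Part (e) is provable $\Sigma^b_1$-completeness \cite{Buss}.
\end{proof}

\section{L\"obian Circles of Interpretations}\label{circles}

We begin with the simplest circle. Let $\varepsilon$ say that $T+\varphi$ proves $(\beta\wedge\Con(T+\varphi))^k$ for some $k$, and let $s$ say that $T+\varphi$ is inconsistent. Reason in $\beta$, assuming $\varepsilon$ and $\Box_\beta(\varepsilon\to s)$. Since $\varepsilon$ is $\exists\Sigma^b_1$, we get $\Box_\beta s$. So $T+\varphi$ interprets an inconsistent theory, and $s$ holds. L\"ob's Theorem now gives $\beta\vdash\varepsilon\to s$, which is the second incompleteness theorem for interpretations.

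It mattered here that $\varepsilon$ is provable whenever it is true. A statement $T+D\succeq T+E$ need not have this property, since it concerns infinitely many theorems. However, any finite piece of it does. The following calculus keeps a list of the $\rhd$-formulas of which a finite piece is available.

\begin{definition}
A \emph{judgment} has the form $L\Rightarrow A$, where $L$ is a finite list of $\rhd$-formulas (repetitions allowed) and $A$ is a modal formula. The \emph{derivable} judgments are generated by two rules.

\emph{Boolean rule.} If $A$ is a tautological consequence of $A_1,\dots,A_n$, where $n\geq0$, then from the judgments $L\Rightarrow A_i$ infer $L\Rightarrow A$.

\emph{L\"ob rule.} Let $\Delta$ be a finite set of $\rhd$-formulas, and let $L'$ consist of $L$ followed by any list of members of $\Delta\cup\{C\rhd\bot\}$. Let $D_1\rhd E_1,\dots,D_m\rhd E_m$ be a subsequence of $L'$, where $m\geq 0$, and put $E_{m+1}=A$. From the judgments
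\[
L'\;\Rightarrow\;\big((A\rhd\bot)\wedge E_l\big)\to(D_1\vee\dots\vee D_{l-1})\qquad(l=1,\dots,m+1)
\]
infer
\[
L\;\Rightarrow\;\textstyle\bigwedge\Delta\to(A\rhd C).
\]
An empty disjunction is $\bot$. A formula $A$ is \emph{derivable} if $L\Rightarrow A$ is derivable for the empty list $L$.
\end{definition}

\begin{remark}
Take $L$ empty, $\Delta=\{A\rhd B\}$ and $C=B\wedge(A\rhd\bot)$, and use the whole of the list $L'=(C\rhd\bot,\;A\rhd B)$. All three premises are tautologies, and the conclusion is the principle $\mathsf W$.
\end{remark}

We now give judgments an arithmetical meaning. Fix a reasonable $T$ and a realization; for the rest of this section we omit the stars. Given a list $L=(F_1\rhd G_1,\dots,F_r\rhd G_r)$ and translations $k_1,\dots,k_r$, define
\begin{equation}\label{nu}
\nu_0=\beta,\qquad \nu_i=\nu_{i-1}\wedge\big(F_i\to(\nu_{i-1}\wedge G_i)^{k_i}\big).
\end{equation}
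Let $\sigma_L$ be the sentence
\[
\text{``there are translations $k_1,\dots,k_r$ such that $T\vdash\nu_r$.''}
\]
For fixed $L$, the sentence $\nu_r$ is computable in polynomial time from $k_1,\dots,k_r$. Hence $\sigma_L$ is $\exists\Sigma^b_1$.

\begin{lemma}\label{descent}
Let $D_1\rhd E_1,\dots,D_m\rhd E_m$ be a subsequence of a list of length $r$, and let $E_{m+1}=A$. Suppose that $\theta$ is a sentence with
\[
\beta+\neg\theta\;\vdash\;E_l\to(D_1\vee\dots\vee D_{l-1})\qquad(l=1,\dots,m+1).
\]
Then $\Sot$ proves that $\nu_r\wedge A\succeq\beta\wedge\theta$ for all translations $k_1,\dots,k_r$.
\end{lemma}

\begin{proof}
Let the subsequence occupy the positions $i_1<\dots<i_m$, and put $i_{m+1}=r+1$. We show by external induction on $l$ that $\nu_{i_l-1}\wedge E_l\succeq\beta\wedge\theta$. The case $l=m+1$ is the lemma.

The sentence $\nu_{i_l-1}$ implies $\beta$, and it implies $\nu_{i_j}$ for each $j<l$. So by hypothesis $\nu_{i_l-1}\wedge E_l$ implies
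\[
(\beta\wedge\theta)\vee\bigvee_{j<l}(\nu_{i_j}\wedge D_j).
\]
By \eqref{nu}, the disjunct $\nu_{i_j}\wedge D_j$ implies a translation of $\nu_{i_j-1}\wedge E_j$. By Theorem \ref{facts}(c) it interprets that sentence, and by the induction hypothesis it interprets $\beta\wedge\theta$. Now apply Theorem \ref{facts}(b).
\end{proof}

\begin{theorem}\label{sound}
If $L\Rightarrow A$ is derivable, then $\beta\vdash\sigma_L\to A$. In particular, every derivable formula belongs to $\All$.
\end{theorem}

\begin{proof}
The second claim follows from the first, since for the empty list $\sigma_L$ is the true, and hence $\beta$-provable, statement that $T\vdash\beta$.

We prove the first claim by induction on derivations. The Boolean rule is immediate, so consider an application of the L\"ob rule. Write $L'=(F_1\rhd G_1,\dots,F_r\rhd G_r)$, and let $L$ consist of its first $q$ entries. Put $\sigma=\sigma_{L'}$, and let $s$ be the realization of $A\rhd\bot$. By the induction hypothesis, Lemma \ref{descent} applies to $L'$ with $\theta=\neg(\sigma\wedge s)$.

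\emph{Step 1: $\beta\vdash\sigma\to s$.} Reason in $\beta$, assuming $\Box_\beta(\sigma\to s)$ and $\sigma$. Theorem \ref{facts}(e) gives $\Box_\beta\sigma$, so $\beta\wedge\theta$ is inconsistent. By $\sigma$, there are translations for which $T\vdash\nu_r$. For these translations,
\[
T+A\;\succeq\;\nu_r\wedge A\;\succeq\;\beta\wedge\theta .
\]
Hence $T+A$ is inconsistent, and $s$ holds. We have shown that
\[
\beta\;\vdash\;\Box_\beta(\sigma\to s)\to(\sigma\to s),
\]
and L\"ob's Theorem completes the step. It follows that Lemma \ref{descent} also applies with $\theta=\neg\sigma$.

For the remaining steps, reason in $\beta$, assuming $\sigma_L$ and $\bigwedge\Delta$. Take $k_1,\dots,k_q$ as provided by $\sigma_L$. For $i>q$, if $F_i\rhd G_i\in\Delta$, let $k_i$ interpret $T+G_i$ in $T+F_i$. Otherwise $F_i$ is $C$, and we let $k_i$ be the identity. These choices determine $\nu_0,\dots,\nu_r$.

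\emph{Step 2: $T+\neg\nu_i\succeq T+C$ for $i=q,\dots,r$.} We use external induction on $i$. The theory $T+\neg\nu_q$ is inconsistent, so it interprets $T+C$. For $i>q$, the sentence $\neg\nu_i$ is equivalent to $\neg\nu_{i-1}\vee\eta$, where
\[
\eta\;=\;F_i\wedge\neg(\nu_{i-1}\wedge G_i)^{k_i}.
\]
By Theorem \ref{facts}(b), it suffices to show $T+\eta\succeq T+C$. This is trivial if $F_i$ is $C$. Otherwise $T+F_i\vdash G_i^{k_i}$, so $T+\eta\vdash(\neg\nu_{i-1})^{k_i}$. As $T+\eta$ also proves the $k_i$-translation of every theorem of $T$, we get
\[
T+\eta\;\succeq\;T+\neg\nu_{i-1}\;\succeq\;T+C.
\]

\emph{Step 3: $T+A\succeq T+C$.} By Theorem \ref{facts}(e), $\beta$ proves that $\nu_r$ is the sentence computed from the translations $k_1,\dots,k_r$, all of these being given by their numerals. Hence $\beta$ proves $\Box_T\nu_r\to\sigma$, and so $\beta\wedge\neg\sigma$ proves $\Con(T+\neg\nu_r)$. Using Lemma \ref{descent}, Theorem \ref{facts}(d) and Step 2 in turn, we obtain
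\[
T+(\nu_r\wedge A)\;\succeq\;\beta\wedge\neg\sigma\;\succeq\;T+\neg\nu_r\;\succeq\;T+C.
\]
Since $A$ implies $(\nu_r\wedge A)\vee\neg\nu_r$, Theorem \ref{facts}(b) and Step 2 give $T+A\succeq T+C$.
\end{proof}

\begin{remark}
The order of the list is essential. In \eqref{nu}, a later translation preserves what the earlier ones need, but an earlier translation knows nothing about the later ones.
\end{remark}

\section{Modal Frames}\label{frames}

\begin{definition}
A \emph{robust frame} is a triple $(W,R,S)$ in which $W$ is a finite nonempty set, $S$ is a preorder on $W$, and $R$ is a relation satisfying (F1) and (F2). Write $R[x]=\{y:xRy\}$. Given a valuation of the variables, truth is defined by the Boolean clauses and
\[
x\Vdash A\rhd B\iff\forall y\in R[x]\,\big(y\Vdash A\to\exists z\in R[x]\,(ySz\wedge z\Vdash B)\big).
\]
\end{definition}

Since $S$ is reflexive, (F2) makes $R$ transitive. The formula $\Box A$ holds at $x$ exactly when $A$ holds throughout $R[x]$.

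We will search for a derivation of a given formula $A_0$, and read off a robust frame if the search fails. Let $\Phi$ consist of $\bot$, the subformulas of $A_0$, and the formula $D\rhd\bot$ for each subformula $D\rhd E$. A \emph{type} is a set $t\subseteq\Phi$ which omits $\bot$, and which contains a formula $F\to G$ of $\Phi$ exactly when $F\notin t$ or $G\in t$. Let $\hat t$ be the conjunction of the members of $t$ and the negations of the other members of $\Phi$.

A \emph{context} is a finite sequence $\Gamma=(\Delta_1,\dots,\Delta_d)$ of sets of formulas $D\rhd E$ with $D,E\in\Phi$. Its list $L(\Gamma)$ consists of $|\Delta_1|$ copies of an enumeration of $\Delta_1$, then $|\Delta_2|$ copies of an enumeration of $\Delta_2$, and so on. Thus every repetition-free sequence from $\Delta_i$ is a subsequence of the $i$th block. We use a context to discard types, as follows.

\medskip
\begin{algorithm}[H]
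 \SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
 \Input{A context $(\Delta_1,\dots,\Delta_d)$ and a set $X$ of types}
 \Output{Sets of types $X_1\supseteq\dots\supseteq X_d$}
 \For{$i=1,\dots,d$}{
  \While{some $D\rhd E\in\Delta_i$, not yet used in round $i$, has $E$ in no member of $X$}{
   use the first such formula: delete from $X$ every type containing $D$\;
  }
  $X_i:=X$\;
 }
 \caption{\texttt{Prune}}
\end{algorithm}
\medskip

The stopping condition of round $i$ gives the following property:
\begin{equation}\label{closure}
\begin{gathered}
\text{if $i\le g\le d$, $\;D\rhd E\in\Delta_i$, and some type in $X_g$ contains $D$,}\\
\text{then some type in $X_i$ contains $E$.}
\end{gathered}
\end{equation}

\begin{definition}
Let $\Gamma=(\Delta_1,\dots,\Delta_{d-1})$ be a context and $t$ a type. For each $A\rhd C\in\Phi\setminus t$, form the context $\Gamma'=(\Delta_1,\dots,\Delta_d)$, where $\Delta_d$ consists of $C\rhd\bot$ and the $\rhd$-formulas in $t$. We call $t$ \emph{$\Gamma$-viable} if, for every such $A\rhd C$,
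\begin{enumerate}[(V1)]
\item $A\rhd\bot$ belongs to none of $\Delta_1,\dots,\Delta_d$; and
\item when \texttt{Prune} is run on $\Gamma'$ and the set of $\Gamma'$-viable types containing $A\rhd\bot$, some type in $X_d$ contains $A$.
\end{enumerate}
\end{definition}

We test (V2) only if (V1) holds. So when the recursion passes from $(\Gamma,t)$ to $(\Gamma',t')$, the set of $\rhd$-formulas of $\Phi$ that belong to the context or to the type grows strictly: it loses nothing, and it gains $A\rhd\bot$. The recursion therefore has depth at most $|\Phi|$.

\begin{lemma}\label{unviable}
If $t$ is not $\Gamma$-viable, then $L(\Gamma)\Rightarrow\neg\hat t$ is derivable.
\end{lemma}

\begin{proof}
We use induction along the recursion. Choose $A\rhd C\in\Phi\setminus t$ for which the definition fails, and let $\Delta$ be the set of $\rhd$-formulas in $t$. It suffices to apply the L\"ob rule with $L=L(\Gamma)$ and $L'=L(\Gamma')$, since $\neg\hat t$ is a tautological consequence of $\bigwedge\Delta\to(A\rhd C)$.

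If (V1) fails, take the one-term subsequence $A\rhd\bot$. Both premises are tautologies.

Otherwise (V2) fails. Let $D_1\rhd E_1,\dots,D_m\rhd E_m$ be the formulas used by \texttt{Prune}, in order of use. They form a subsequence of $L'$. Put $E_{m+1}=A$, and fix $l\le m+1$. After the first $l-1$ deletions, no remaining type contains $E_l$. So any type $t'$ that contains $A\rhd\bot$ and $E_l$, but none of $D_1,\dots,D_{l-1}$, fails to be $\Gamma'$-viable. By induction, $L'\Rightarrow\neg\hat t'$ is derivable for every such $t'$. The Boolean rule then gives the $l$th premise.
\end{proof}

\begin{lemma}\label{viable}
If $t_0$ is viable for the empty context, then $\hat t_0$ is true at some world of a model on a robust frame.
\end{lemma}

\begin{proof}
We build a tree. A node $x$ at depth $d$ carries a context $\Gamma(x)$ of length $d$ and a $\Gamma(x)$-viable type $t(x)$. If $d>0$, it also carries a \emph{grade} $g(x)\in\{1,\dots,d\}$. The root carries the empty context and $t_0$.

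Suppose that $x$ has depth $d-1$. For each $A\rhd C\in\Phi\setminus t(x)$, take $\Gamma'$ and $X_1,\dots,X_d$ as in (V2). For each $g\le d$ and each $t'\in X_g$, give $x$ a child with context $\Gamma'$, type $t'$ and grade $g$. These children form the \emph{cluster} of $x$ for $A\rhd C$. The root forms a cluster by itself. The tree is finite, since its depth is bounded by the depth of the recursion.

Let $ySz$ hold when $z$ is a member, or a descendant of a member, of the cluster containing $y$. For $x$ of depth $i-1$, let $xRz$ hold when $z$ is a proper descendant of $x$ and $g(z)\geq i$.

The relation $S$ is a preorder which never decreases depth, so (F1) holds. Suppose that $xRy$, $ySz$ and $zRu$. The cluster containing $y$ consists of proper descendants of $x$, so $z$ and $u$ are proper descendants of $x$ too. The grade of $u$ exceeds the depth of $z$, and hence that of $x$. So $xRu$, and (F2) holds.

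Make a variable true at $x$ when it belongs to $t(x)$. We show by induction on $F\in\Phi$ that $x\Vdash F$ if and only if $F\in t(x)$. Only $\rhd$-formulas need attention. Let $x$ have depth $i-1$.

Suppose that $D\rhd E\in t(x)$, that $xRy$, and that $D\in t(y)$. The $i$th entry of $\Gamma(y)$ contains $D\rhd E$, and $g(y)\geq i$. By \eqref{closure}, the cluster containing $y$ has a member $z$ of grade $i$ with $E\in t(z)$. Then $ySz$ and $xRz$. So $x\Vdash D\rhd E$.

Suppose that $A\rhd C\in\Phi\setminus t(x)$. By (V2), the cluster of $x$ for $A\rhd C$ has a member $y$ of grade $i$ with $A\in t(y)$, and thus $xRy$. Let $ySz$ and $xRz$. The $i$th entry of $\Gamma(z)$ contains $C\rhd\bot$, and $g(z)\geq i$. No type contains $\bot$, so \eqref{closure} gives $C\notin t(z)$. So $x\not\Vdash A\rhd C$.
\end{proof}

\begin{theorem}\label{modalcomplete}
Every formula valid on all robust frames is derivable.
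\end{theorem}

\begin{proof}
Let $A_0$ be valid. By Lemma \ref{viable}, no type omitting $A_0$ is viable for the empty context. By Lemma \ref{unviable}, $\neg\hat t$ is derivable for each such type $t$. The Boolean rule gives $A_0$.
\end{proof}

\section{Modal Theories}\label{theories}

It remains to realize each robust frame by a theory. We first recall the usual semantics, following de Jongh and Veltman \cite{dJV}. A finite \emph{Veltman frame} consists of a finite set $W$, a transitive irreflexive relation $R$, and for each $x$ a preorder $S_x$ on $R[x]$ that contains the restriction of $R$ to $R[x]$. Truth is defined as in Section \ref{frames}, with $S_x$ in place of $S$. The formulas valid on such a frame include $\IL$, and they are closed under substitution, modus ponens and necessitation. We call the frame \emph{persistent} if $xRy$, $yRz$ and $zS_xu$ imply $zS_yu$.

Throughout this section, $U$ is $\ISig$, given by a fixed finite list of axioms.

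\begin{theorem}[Visser]\label{ilp}
If a formula $F$ is true at some world of a model on a finite persistent Veltman frame, then there is a realization $\circ$ in $U$ such that $U+F^\circ$ is consistent.
\end{theorem}

\begin{proof}
Persistent frames validate $\mathbf{ILP}$ \cite{dJV}, so $\mathbf{ILP}\nvdash\neg F$. By \cite{Visser90} (see also \cite{Zambella}), $\mathbf{ILP}$ is the interpretability logic of every $\Sigma_1$-sound, finitely axiomatized sequential theory containing $\mathsf I\Delta_0+\mathsf{SupExp}$. The theory $U$ is such a theory.
\end{proof}

\begin{definition}
A \emph{modal theory} is a theory $U+\{\psi(\bar n):n\in\mathbb N\}$, with the evident definition of its axioms, where $\psi(v)$ is a formula all of whose numerical instances are provable in $U$.
\end{definition}

A modal theory is reasonable, and it has the same theorems as $U$. But $U$ need not be able to prove this. In a nonstandard model, an instance $\psi(\bar n)$ can supply a new axiom when $n$ codes a suitable proof, much as an agent of \cite{BCFHLY} acts on finding one.

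\begin{theorem}\label{arithcomplete}
If $A_0$ fails on a robust frame, then $A_0\notin\IL(T)$ for some modal theory $T$.
\end{theorem}

\begin{proof}
Let $A_0$ be false at the world $w$ of a model on a robust frame $(W,R,S)$. Write $\|F\|\subseteq W$ for the truth set of a formula $F$ in this model.

\emph{A persistent frame.} Form $W'$ by adding a new point $m_x$ for each $x\in W$. Extend $S$ to a preorder $S'$ on $W'$ by putting $m_xS'm_x$, and $yS'm_x$ whenever $ySx$. For $x,y\in W$, put
\[
xPy\iff\exists z\,(xRz\wedge zSy),\qquad\quad xPm_y\iff x=y\ \text{ or }\ xPy.
\]
The new points have no $P$-successors. Then $R\subseteq P\subseteq S'$, and $aPb$ and $bS'c$ together imply $aPc$. In particular $P$ is transitive, and by (F1) it is irreflexive. Taking $S_a$ to be the restriction of $S'$ to $P[a]$, we get a persistent Veltman frame on $(W',P)$.

The new points ensure that, for $x,y\in W$,
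\begin{equation}\label{marker}
P[y]\subseteq P[x]\quad\text{implies}\quad R[y]\subseteq R[x].
\end{equation}
Indeed, $m_y\in P[y]$, so the hypothesis gives $x=y$ or $xPy$. In the second case (F2) applies.

\emph{Its realization in $U$.} For each $a\in W'$ take a variable $p_a$ that is true only at $a$. For $X\subseteq W'$ put $[X]=\bigvee_{a\in X}p_a$, and let $h=|W'|$. Let $\chi$ be the conjunction of
\begin{itemize}
\item the statement that exactly one $p_a$ holds;
\item the formula $\Box^h\bot$;
\item for each $a\in W'$ and each formula $H$ of the form $[X]\rhd[Y]$ or $\Box[X]$, the formula $p_a\to H$ if $H$ is true at $a$ in the persistent model, and $p_a\to\neg H$ if it is false.
\end{itemize}
Then $\chi$ is true throughout $W'$. By Theorem \ref{ilp}, there is a realization $\circ$ in $U$ for which $U+\kappa+p_w^\circ$ is consistent, where $\kappa=\chi^\circ\wedge\Box_U\chi^\circ$. We write $\lambda(X)$ for $[X]^\circ$. Since $U\vdash\kappa\to\Box_U\kappa$,
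\begin{equation}\label{nec}
U+\kappa\vdash\varphi\quad\text{implies}\quad U+\kappa\vdash\Box_U\varphi.
\end{equation}

\emph{The theory.} For $x\in W$, let $\gamma_x(v)$ say that $v$ codes a pair of $U$-proofs, one of $\lambda(P[x])$ and one of $\Box_U^{h-1}\bot$. Put
\[
\psi(v)=\bigwedge_{x\in W}\big(\gamma_x(v)\to\lambda(R[x])\big),\qquad T=U+\{\psi(\bar n):n\in\mathbb N\}.
\]
Since $U$ is sound, each $\gamma_x(\bar n)$ is false, and so refutable in $U$. Thus $T$ is a modal theory.

The theory $U$ proves that each numerical instance of $\gamma_x$ is provable if true and refutable if false. Using $\Sigma_1$-collection, it therefore proves that $T$ has the same theorems as
\[
U+\{\lambda(R[x]):x\in W\text{ and }\exists v\,\gamma_x(v)\}.
\]
Fix $y\in W$ and reason in $U+\kappa+p_y^\circ$. By $\chi^\circ$, the statement $\exists v\,\gamma_x(v)$ holds exactly for those $x$ with $P[y]\subseteq P[x]$. These include $y$ itself. For each of them, $\lambda(R[y])$ implies $\lambda(R[x])$, by \eqref{marker}. We conclude that
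\begin{equation}\label{local}
U+\kappa+p_y^\circ\;\vdash\;\text{``$T$ and $U+\lambda(R[y])$ have the same theorems.''}
\end{equation}

\emph{The realization in $T$.} Define $*$ by $p^*=\lambda(\|p\|)$. We show by induction on $F$ that
\begin{equation}\label{truth}
U+\kappa\;\vdash\;\lambda(W)\to\big(F^*\leftrightarrow\lambda(\|F\|)\big).
\end{equation}
The atomic and Boolean cases hold because exactly one $p_a^\circ$ is true. Consider $F\rhd G$. Fix $y\in W$, and put $X=R[y]\cap\|F\|$ and $Y=R[y]\cap\|G\|$.

Reason in $U+\kappa+p_y^\circ$. By \eqref{nec}, $U$ proves both induction hypotheses, and it proves that exactly one $p_a^\circ$ holds. So by \eqref{local}, $T+F^*$ has the same theorems as $U+\lambda(X)$, and $T+G^*$ has the same theorems as $U+\lambda(Y)$. Hence $(F\rhd G)^*$ is equivalent to $([X]\rhd[Y])^\circ$. By $\chi^\circ$, this holds exactly when $[X]\rhd[Y]$ is true at $y$ in the persistent model. As $X,Y\subseteq P[y]$, that means that every member of $X$ is $S$-related to a member of $Y$, which is the condition $y\in\|F\rhd G\|$. This proves \eqref{truth}.

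It follows that the consistent theory $U+\kappa+p_w^\circ$ proves $\neg A_0^*$. So $U\nvdash A_0^*$. Since $T$ and $U$ have the same theorems, $T\nvdash A_0^*$.
\end{proof}

\begin{theorem}\label{main}
For a modal formula $A$, the following are equivalent:
\begin{enumerate}[(i)]
\item $A$ is derivable by the Boolean rule and the L\"ob rule;
\item $A\in\All$;
\item $A\in\IL(T)$ for every modal theory $T$;
\item $A$ is valid on every robust frame.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{sound} shows that (i) implies (ii), and (ii) trivially implies (iii). Theorem \ref{arithcomplete} shows that (iii) implies (iv), and Theorem \ref{modalcomplete} shows that (iv) implies (i).
\end{proof}

\begin{corollary}\label{pspace}
The logic $\All$ is decidable, and it is PSPACE-complete.
\end{corollary}

\begin{proof}
By Theorem \ref{main} and Lemmas \ref{unviable} and \ref{viable}, $A_0\in\All$ exactly when no type omitting $A_0$ is viable for the empty context. To run \texttt{Prune} we need only store the list of formulas used so far. We can test whether a remaining type contains $E$ by running through the types one at a time and testing viability recursively. Each call needs polynomial space, and the recursion has depth at most $|\Phi|$.

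For hardness, a formula built from $\Box$ and the Boolean connectives is valid on all robust frames exactly when it is valid on all finite strict partial orders. (Such an order $R$ becomes a robust frame when $S$ is its reflexive closure.) These formulas form $\mathbf{GL}$, which is PSPACE-hard \cite{CZ}.
\end{proof}

\section{Obstacles to Finite Axiomatization}\label{obstacles}

The earliest candidates for $\All$ extended $\IL$ by finitely many schemes. Could a longer finite list succeed? It cannot, even if we allow infinitely many schemes with a bound on the number of variables.

\begin{theorem}\label{nonfinite}
For no $k$ can $\All$ be obtained from $\IL$ and a set of formulas with at most $k$ variables each, by closing under substitution, modus ponens and necessitation.
\end{theorem}

\begin{proof}
Fix $n>2^k$. Define $Z_0=\Diamond p_0\wedge\Box q$ and $Z_l=(p_{l-1}\rhd p_l)\wedge\Diamond Z_{l-1}$, and consider
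\begin{equation}\label{long}
Z_n\to\Diamond(p_n\wedge\Box q).
\end{equation}
(This formula is modelled on the ``broad series'' of \cite{GJ20}.) Suppose that $Z_n$ holds at a world $x_n$ of a robust frame. There is a chain $x_nRx_{n-1}R\cdots Rx_0Rz_0$ with $x_l\Vdash Z_l$ and $z_0\Vdash p_0$. We successively find $z_l\in R[x_l]$ with $z_{l-1}Sz_l$ and $z_l\Vdash p_l$. By (F2), $R[z_n]\subseteq R[x_0]$, so $z_n\Vdash\Box q$. Hence \eqref{long} belongs to $\All$.

It suffices to find a Veltman frame $\mathcal F$ which refutes \eqref{long} but validates every member of $\All$ with at most $k$ variables. Its worlds are $x_0,\dots,x_n,y_0,\dots,y_n,u$, with
\[
x_lRx_i\ (i<l),\qquad x_lRy_i\ (i\le l),\qquad x_lRu\ (l\geq1),\qquad y_nRu.
\]
The preorders $S_{x_0}$ and $S_{y_n}$ each have a single point. For $l\geq1$, the preorder $S_{x_l}$ on $R[x_l]$ relates
\begin{itemize}
\item every world to itself and to $u$;
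\item each $x_i$ to $x_0,\dots,x_i$ and to $y_0,\dots,y_l$;
\item $y_{l-1}$ to $y_l$.
\end{itemize}
If $p_i$ is true only at $y_i$ and $q$ is true only at $y_0$, then \eqref{long} fails at $x_n$.

Now take any valuation of $k$ variables on $\mathcal F$. Two of $y_0,\dots,y_{n-1}$ agree on these variables, say $y_s$ and $y_{t-1}$, where $s<t-1<n$. Neither has an $R$-successor, so they agree on all formulas in these variables.

We build a robust frame $\mathcal G$ with worlds $x_l$, $y_i^j$ and $u^j$, for $0\le l,i,j\le n$. Put
\[
x_lRx_i\ (i<l),\quad x_lRy_i^j\ (i,j\le l),\quad x_lRu^j\ (j\le l,\ l\geq1),\quad y_n^jRu^j,
\]
and let $S$ be the partial order generated by
\[
x_lSx_i\ (i<l),\quad x_lSy_i^j\ (j\le l),\quad y_i^jSu^j,\quad y_{i-1}^jSy_i^j\ (i\geq\max(j,1),\ i\neq t).
\]
Condition (F1) is clear. For (F2), let $aRb$, $bSc$ and $cRd$. Then $a$ is some $x_l$. If $c=x_i$, then $i<l$ and $R[x_i]\subseteq R[x_l]$. Otherwise $c=y_n^j$ and $d=u^j$, with $j\le l$. Here $l\geq1$, because the only $R$-successor of $x_0$ is $y_0^0$, and the missing link at $t$ separates it from $y_n^0$. In both cases $x_lRd$.

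Let $\pi\colon\mathcal G\to\mathcal F$ erase superscripts, and pull the valuation back along $\pi$. We claim that $\pi$ preserves the truth values of all formulas in our $k$ variables. In the induction, the only nontrivial case is a $\rhd$-formula at a world $x_l$. In either frame, let the \emph{reach} of $b\in R[x_l]$ be the set of members of $R[x_l]$ to which $b$ is related by $S$ or $S_{x_l}$, respectively.

Each member of $R[x_l]$ in $\mathcal F$ has a preimage in $R[x_l]$, namely $x_i$, $y_i^l$ or $u^l$, whose reach is mapped into its own. So a $\rhd$-formula true at $x_l$ in $\mathcal G$ is true at $x_l$ in $\mathcal F$.

Conversely, for $b\in R[x_l]$ in $\mathcal G$, the image of the reach of $b$ contains the reach of $\pi(b)$, except when $l=t$ and $\pi(b)=y_{t-1}$. In that case the image still contains $y_{t-1}$ and $u$. This is enough, because $y_s$ satisfies the same formulas as $y_{t-1}$ and has reach $\{y_s,u\}$. So a $\rhd$-formula true at $x_l$ in $\mathcal F$ is true at $x_l$ in $\mathcal G$, and the claim follows.

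By Theorem \ref{main}, every member of $\All$ is valid on $\mathcal G$. Since $\pi$ is onto and the valuation was arbitrary, every member with at most $k$ variables is valid on $\mathcal F$.
\end{proof}

\section{A Philosophical Digression}\label{digression}

One might fear that a question containing the word ``reasonable'' has as many answers as the word has readings. Theorem \ref{main} limits this freedom. Any class of reasonable theories that includes the modal theories has the same common logic. So we may require sequentiality, soundness, exponentiation or $\Sigma_1$-induction, in any combination, without changing the answer.

It does matter that a theory comes with a description of its axioms, as it must if $T+A\succeq T+B$ is to be a sentence of arithmetic. Our counterexamples have the same theorems as $\ISig$, and differ from it only in what they can prove about their own axioms. For a particular theory with a particular natural axiomatization, Theorem \ref{main} gives a lower bound on its interpretability logic and need not give more.

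The answer also vindicates part of an old conjecture. On finite Veltman frames, $\mathsf W$ forbids cycles made of $S_w$-steps and at least one $R$-step, and $\mathsf M_0$ says that $wRx$, $xRy$, $yS_wz$ and $zRu$ imply $xRu$. Conditions (F1) and (F2) are these two conditions with the subscript $w$ erased. Visser's candidate $\IL+\mathsf W+\mathsf M_0$ \cite{Visser91} thus had the right frame conditions. The missing principles are those that appear when all worlds share one relation $S$.

\section{Open Problems}\label{open}

We close with some questions that our results leave open.
\begin{itemize}
\item Our calculus uses lists as auxiliary syntax. Is there a transparent infinite family of ordinary axiom schemes for $\All$? In particular, how much of it follows from $\mathsf W$ and the two series of \cite{GJ20}?
\item Is $\All$ the interpretability logic of a single naturally occurring theory?
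\item Does $\All$ have the Craig interpolation property?
\end{itemize}

\end{document}
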